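# Lebesgue measure of the spectrum of iterated monodromy groups and the associated invariant curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the post-critically finite polynomials whose Schreier graphs can have a spectrum of positive Lebesgue measure. This happens for some choice of weights exactly when an iterate has a small Julia set which is an arc or a Jordan curve. For all other polynomials, including $z^2+i$, the spectrum has measure zero for all weights. In every case the spectrum agrees, up to a null set, with the absolutely continuous spectrum of finitely many orbital graphs. We also obtain spectra of positive measure for hyperbolic rational maps whose Julia set is a Sierpiński carpet.

## Introduction

A post-critically finite polynomial determines a self-similar group, and the Schreier graphs of this group converge to the Julia set [Nek]. Their geometry is well understood, but their spectra are known only in scattered examples. The usual method derives a rational renormalization map from the recursion defining the group and studies its iterates. This succeeds when the map fibers over a one-dimensional one [BG, GNS, DGL].

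The Basilica polynomial $z^2-1$ has a renormalization map with no such fibration. Its spectrum was studied in [GZ, BGJRT, ADMRT], and Bedford,Ang, Grigorchuk and Lyubich [BDGL] showed that it has positive Lebesgue measure. For $z^2+i$, Grigorchuk, Savchuk and Šunić [GSS] found a three-dimensional map and left the spectral problem open; see also [GS]. Here we identify the feature of a polynomial which is responsible for positive measure, in every degree.

Let $f$ be a post-critically finite polynomial with Julia set $J$ and postcritical set $P\subset\mathbb C$. A *spider* is a family of disjoint arcs, called legs, joining the points of $P$ to $\infty$. Choose a base point $t$ off the spider. Let $a_p$ be the loop which crosses the leg of $p$ once, positively, and crosses no other leg. These generators are *standard* if the preimage of the spider under some iterate of $f$ contains a spider isotopic to it relative to $P$. Standard generators always exist (see the Appendix), and the usual generators for $z^2-1$ and $z^2+i$ are standard.

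The loops act by monodromy on $f^{-n}(t)$, with Schreier graph $\Gamma_n$. For weights $w_p>0$, set
$$H=\sum_{p\in P}w_p(a_p+a_p^{-1}),\qquad \Sigma=\overline{\bigcup_n\operatorname{spec}(H\text{ on }\Gamma_n)}.$$
The operator $H$ also acts on the *orbital graphs*, which are the Schreier graphs of the orbits in the boundary of the tree of preimages of $t$.

A **wire** of $f$ is an arc or a Jordan curve $\gamma\subset J$ which is a connected component of $f^{-m}(\gamma)$ for some $m\ge1$. Thus a wire is a small Julia set on which an iterate acts as a Chebyshev polynomial or as a power map.

• **Main Theorem.** *For a post-critically finite polynomial $f$, the following are equivalent.*

1. *$f$ has a wire.*
2. *For some standard generators and weights, $\Sigma$ has positive Lebesgue measure.*
3. *For some standard generators and weights, some orbital graph has absolutely continuous spectrum.*

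*If $f$ has no wire, then for all standard generators and all weights, $\Sigma$ is the union of a Cantor set of measure zero and an at most countable set.*

Every hyperbolic post-critically finite polynomial has a wire. The polynomial $z^2+i$ has none, and neither has $z^d+c$ when $d\ge3$ and $0$ is strictly preperiodic. The Main Theorem follows from three statements.

• **Theorem A.** *Fix standard generators and weights. There are at most $2|P|$ orbital graphs such that $\Sigma$ is, up to a null set, the union of the essential supports of their absolutely continuous spectra.*

• **Theorem B.** *Fix standard generators and weights. If an orbital graph has absolutely continuous spectrum, then $f$ has a wire.*

• **Theorem C.** *Suppose that $f$ has a wire. For suitable standard generators there is a nonzero vector $w^0$ of nonnegative weights such that the length of $\Sigma\cap[-2,2]$ tends to $4$ as $w\to w^0$. The same holds for a hyperbolic post-critically finite rational map having a periodic Fatou component which is a Jordan domain, with any finite generating set containing a small loop around its center.*

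The last assertion covers Sierpiński carpet Julia sets, which are not finitely ramified. Combined with [BDGL], Theorem A gives absolutely continuous spectrum for the Basilica group.

The words "for some weights" cannot be replaced by "for all weights". The polynomial $(3z-z^3)/2$ has wires, but for equal weights its spectrum is a null Julia set together with a countable set [GNS]. When there is a wire, we do not determine all the weights giving positive measure, and we do not prove that $\Sigma$ is nowhere dense.

Let us indicate where the tools come from. Reducing a cell to its boundary by a Schur complement is the basis of Sabot's theory [Sab]. Section 4 adapts to graphs the value distribution argument of Breimesser–Pearson [BP] and Remling [Rem], together with an integral bound in the manner of Last–Simon [LS]. Spectra of measure zero were obtained from one-dimensional theory for linear Schreier graphs in [GLN], and for metric tiling graphs in [BS]. Theorem C combines a multiscale argument in the style of Fröhlich–Spencer [FS] with the periodic approximation familiar from limit-periodic operators. It is modeled on the Chebyshev attractor of [BDGL].

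**Structure of the paper.** Notations are fixed in §1, and §2 collects general properties of the graphs and their Green functions. Theorem A is proved in §3. In §4 we show that a ray carrying absolutely continuous spectrum cannot branch, and in §5 we turn such a ray into a wire. Theorem C is proved in §6, and §7 contains the conclusion and the examples. The Appendix constructs the spiders.

## 1. Notations

- $|A|$ is the Lebesgue measure of a set $A\subset\mathbb R$, or the cardinality of a finite set.
- $\mathbb H$ is the upper half-plane, with hyperbolic distance $d_{\mathbb H}$. A *Herglotz function* is a holomorphic map $F:\mathbb H\to\mathbb H$. We write $F(E)$ for $F(E+i0)$.
- $H_Y$ is the operator of a labeled graph $Y$. An edge labeled $p$ from $u$ to $v$ adds $w_p$ to the entry $(u,v)$ and to the entry $(v,u)$.
- $G_Y(u,v)=G_Y(u,v;z)$ is an entry of $(H_Y-z)^{-1}$.
- A *cactus* is a connected graph in which each edge lies on at most one cycle. Loops and double edges count as cycles.
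- A *branch* of $Y$ at $v$ is a component of $Y\setminus\{v\}$, with $v$ reattached.
- A *splitting* at $v$ is a decomposition $Y=Y^-\cup Y^+$ into connected subgraphs sharing only the vertex $v$.
- Limits of rooted labeled graphs are local limits. We pass to subsequences without comment.
- Convergence in measure is understood on bounded sets. A sequence of functions is *tight* if it is bounded in measure on bounded sets.

## 2. General properties of the graphs and of their Green functions

### 2.1. Tiles and limit graphs

Since $\Gamma_{n+1}$ covers $\Gamma_n$, passing to an iterate does not change $\Sigma$. In §§2–5 we therefore assume that the spider is invariant under $f$ itself, up to isotopy, and that $f(P)$ consists of fixed points. We use the following standard facts [Nek, Chapters 3, 5 and 6].

**(F1)** The graph $\Gamma_n$ is the preimage under $f^n$ of a bouquet of loops. It is a cactus. Its cycles are the orbits of the generators. Each cycle surrounds one point of $f^{-n}(P)$, and its length is the local degree of $f^n$ there.

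**(F2)** The vertices are labeled by the words of length $n$ in an alphabet $X$, so that $f$ deletes the last letter and $h(uv)=h(u)\,h|_u(v)$ for each group element $h$. For each $q\in P$, exactly one edge of $\Gamma_n$ has section $a_q$, and this edge lies on the cycle surrounding $q$. All other edges have trivial section.

We call these $|P|$ edges *port edges* and their endpoints *ports*. Deleting them from $\Gamma_n$ gives a connected graph $T_n$. By (F2), $\Gamma_{n+m}$ is obtained from $\Gamma_m$ by replacing each vertex with a copy of $T_n$, called an *$n$-tile*, and attaching the old edges at the ports.

**(F3)** There is a finite set $\mathcal N$ such that, for each $h$, all sections $h|_u$ with $u$ long enough lie in $\mathcal N$. Hence a ball of given radius meets at most $|\mathcal N|$ of the $n$-tiles when $n$ is large.

**(F4)** The edges of $\Gamma_n$ have exponentially small diameter in $\mathbb C$. For a left-infinite word $y=\dots y_2y_1$, the vertices $y[n]=y_n\dots y_1$ converge, uniformly in $y$, to a point $\Pi(y)\in J$. One has $\Pi(y)=\Pi(y')$ if and only if the graph distance from $y[n]$ to $y'[n]$ is bounded.

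This distance is nondecreasing in $n$, because deleting the first letter collapses tiles. If $q\in P\cap J$, the cycle surrounding $q$ has bounded length, so its ports converge to $q$. We call them *Julia ports*. For the other points of $P$, the length of the cycle tends to infinity.

A *limit graph* is a limit of rooted graphs $(\Gamma_{n_k},u_k)$ with $n_k\to\infty$. Orbital graphs are limit graphs, and so are limits of limit graphs. A limit graph $Z$ is an infinite cactus whose spectrum lies in $\Sigma$. It comes with compatible coverings $\pi_n:Z\to\Gamma_n$ and is partitioned into $n$-tiles. The edges of an infinite orbit of a generator are bridges.

**Lemma 2.1.** (i) *A limit graph has finitely many ends.*

(ii) *Let $n_k\to\infty$, and let each $Z_k$ be a limit graph or a graph $\Gamma_m$ with $m\ge n_k$. Suppose that $(Z_k,u_k)\to Z'$ and $(\Gamma_{n_k},\pi_{n_k}u_k)\to Z_0$. Then the covering $Z'\to Z_0$ has finite degree and is trivial outside finitely many edges of $Z_0$. It is trivial unless $Z_0$ contains the cycle of a Julia port, and $Z_0$ contains at most one such cycle.*

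*Proof.* By (F3), every ball lies in a finite set with at most $2|P||\mathcal N|$ outgoing edges. This proves (i).

The graph $Z_0$ contains at most $|P|$ limits of port edges, and the covering is trivial over their complement. The lifts of an infinite component of this complement give distinct ends of $Z'$, so the degree is finite. The cycles of a cactus generate its fundamental group, and a finite cycle of $Z_0$ containing a port edge belongs to a Julia port. Finally, the Julia ports of different points of $P$ converge to different points, so their graph distance tends to infinity. ∎

**Lemma 2.2.** *Let $C$ be a cycle of length $k$ in a limit graph $Z$. Suppose that deleting the edges of $C$ leaves at least three infinite components. Then the $k$ components, rooted at the vertices of $C$, are isomorphic.*

*Proof.* Suppose first that $C$ lies in an $n_0$-tile. For each $n\ge n_0$, every infinite component contains a port of the $n$-tile containing $C$. Thus three ports of $T_n$ are attached to three different vertices of a cycle lying in an $n_0$-tile.

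In a cactus, a triple of vertices is separated in this way by at most one cycle. If a triple of ports is separated by a cycle of $T_n$, then in $T_{n+m}$ it is separated by the refinement of that cycle, which lies in no $m$-tile. So each triple of ports can occur above for only finitely many $n$. This is a contradiction.

Therefore, for every $n$, the cycle $\pi_n(C)$ contains a port edge and surrounds a point $q_n\in P$. We have $f(q_{n+1})=q_n$, so $q_n$ is a fixed point independent of $n$. It is not critical, since $C$ is finite. Hence $\pi_n(C)$ is a loop. Apply Lemma 2.1(ii) to the constant sequence $Z$. The resulting covering is trivial over the complement of this loop, which proves the lemma. ∎

### 2.2. Open and closed ends

Green functions on $\mathbb H$ are continuous under local limits, and $G_Y(u,v;z)$ tends to zero as the distance from $u$ to $v$ tends to infinity. We also use two classical facts [Gar]. A nonzero quotient of bounded holomorphic functions has finite nonzero boundary values almost everywhere. The boundary values of a sequence of Herglotz functions with $F_k(i)$ bounded are tight. By polarization, all entries of Green functions are tight.

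Set $\kappa(w)=(w-i)/(w+i)$.

**Lemma 2.3.** *Let $F_k\to F$ locally uniformly, where all the functions are Herglotz. Then $\kappa\circ F_k\to\kappa\circ F$ weak-$*$ in $L^\infty(\mathbb R)$. Moreover, $F_k\to F$ in measure on the set where $F(E)$ is real.*

*Proof.* The functions $\kappa\circ F_k$ are bounded by $1$ and their Poisson integrals converge. This gives the first claim. Where $F$ is real we have $|\kappa\circ F|=1$, and therefore
$$|\kappa\circ F_k-\kappa\circ F|^2\le 2-2\operatorname{Re}\big((\kappa\circ F_k)\,\overline{\kappa\circ F}\big).$$
Integrate this inequality over a bounded subset. ∎

Let $Y$ be a cactus with finitely many ends. For each end $e$, choose a branch $Y_e$, at a vertex $c_e$, whose only end is $e$. Put
$$A_e=\{E:\operatorname{Im}G_{Y_e}(c_e,c_e;E)>0\}.$$
We say that $e$ is *open* on a set $A$ if $|A\setminus A_e|=0$, and *closed* on $A$ if $|A\cap A_e|=0$.

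**Lemma 2.4.** *For every vertex $v$, the set $\{E:\operatorname{Im}G_Y(v,v;E)>0\}$ equals $\bigcup_eA_e$ up to a null set.*

*Proof.* Choose the branches disjoint and eliminate their interiors by a Schur complement. We obtain a finite symmetric matrix. At real energy, its imaginary part is diagonal and supported at the vertices $c_e$. Thus
$$\operatorname{Im}G_Y(v,v)=\sum_e|G_Y(v,c_e)|^2\operatorname{Im}\big(-1/G_{Y_e}(c_e,c_e)\big)$$
almost everywhere. The weights are positive, so the expansion at infinity shows that $G_Y(v,c_e)\not\equiv0$. Its boundary values are therefore nonzero almost everywhere. ∎

The same identity, applied inside $Y_e$, shows that $A_e$ is independent of the branch up to a null set. The union $\bigcup_eA_e$ is an essential support of the absolutely continuous spectrum of $H_Y$.

## 3. The spectrum and the absolutely continuous spectrum

*Proof of Theorem A.* Let $Q_n(z)$ be the Schur complement of $H_{T_n}-z$ onto the set of ports. Pass to a subsequence along which the mutual distances of the ports in $T_n$ are constant or tend to infinity, and along which $(\Gamma_n,r)$ converges to a graph $Z_r$ for each port $r$.

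Then $Q_n\to Q$ on $\mathbb H$. The matrix $Q$ is block diagonal, and its blocks are the classes of ports at bounded distance from one another. Let $\mathcal A$ be the union of the sets $A_e$ over the ends of the graphs $Z_r$. By Lemma 2.4, $Q(E)$ is real for almost every $E\notin\mathcal A$. Apply Lemma 2.3 to the quadratic forms of $-Q_n$. After a further extraction,
$$Q_n(E)\to Q(E)\quad\text{for almost every }E\notin\mathcal A.\tag{1}$$

Now consider all the ports of the $n$-tiles of $\Gamma_{n+m}$. Join two of them if they lie in the same block of the same tile, or if they are the endpoints of a gluing edge. Call the resulting connected components *junctions*.

A connected set of $2|P||\mathcal N|+1$ ports would have bounded diameter in $\Gamma_{n+m}$ and would meet more than $|\mathcal N|$ tiles. By (F3), this is impossible for large $n$. Hence junctions have bounded size, uniformly in $m$.

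The Schur complement of $H_{\Gamma_{n+m}}-z$ onto the ports is the sum of one copy of $Q_n(z)$ for each tile and of the operator of the gluing edges. If we replace $Q_n$ by $Q$, it becomes a direct sum over the junctions. Its summands belong to a finite list $M_1(z),\dots,M_s(z)$, independent of $n$ and $m$. We have $\operatorname{Im}M_i(z)\le-\operatorname{Im}z$. Thus $\det M_i\not\equiv0$, and all the $M_i(E)$ are invertible for almost every $E$.

Fix such an $E$ which satisfies (1) and is not an eigenvalue of the interior of any $T_n$. For a large $n$ and all $E'$ in a neighborhood of $E$, the number $E'$ is not an eigenvalue of the interior of $T_n$, and
$$\|Q_n(E')-Q(E)\|<\min_i\|M_i(E)^{-1}\|^{-1}.$$
Then $H_{\Gamma_{n+m}}-E'$ is invertible for every $m$. Hence $E\notin\Sigma$.

This proves $|\Sigma\setminus\mathcal A|=0$. We also have $|\mathcal A\setminus\Sigma|=0$, since the spectrum of each $Z_r$ lies in $\Sigma$. Finally, by Lemma 2.1(ii), each $Z_r$ is a finite cover of an orbital graph, and its ends are copies of the ends of that graph. ∎

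## 4. Open rays do not branch

Assume in this section and the next that some limit graph has an end $e$ with $|A_e|>0$. Call an end *cyclic* if it is an end of an infinite orbit of a generator. We choose a limit graph $Z$, an end $e$, and a ray $(v_k)_{k\ge0}$ converging to $e$, as follows.

- **Case I.** Some limit graph has a cyclic end with $|A_e|>0$. We take this end, and a half-orbit as the ray.
- **Case II.** All cyclic ends of all limit graphs are closed on $\mathbb R$. We take any end with $|A_e|>0$, and a geodesic ray.

Put $A=A_e$. After shortening the ray, there is a splitting $Z_o^\pm$ at $o=v_0$ such that $Z_o^+$ contains the ray and has only one end.

### 4.1. Transfer along the ray

For a splitting $Y^\pm$ at a vertex $v$, define the Herglotz functions
$$h^\pm(z)=-\frac1{G_{Y^\pm}(v,v;z)}-\frac z2 .$$
They satisfy $\operatorname{Im}h^\pm\ge\frac12\operatorname{Im}z$ and $h^++h^-=-1/G_Y(v,v)$.

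Consider a splitting of $Z$ at a vertex $v\ne o$ of the ray, with $o\in Z^-$ and $e$ an end of $Z^+$. The graph $Z_o^+\cap Z^-$ is finite and connected. Its Schur complement onto $\{o,v\}$ gives real rational functions $\alpha,\beta,b$ with $b\not\equiv0$ and
$$h_o^+=\alpha-\frac{b^2}{\beta+h_v^+},\qquad h_v^-=\beta-\frac{b^2}{\alpha+h_o^-}.$$
For $c\in\mathbb H$, put $B_v^c=\beta-b^2/(\alpha+c)$. This is again a Schur complement, and $\operatorname{Im}B^c_v\ge\frac12\operatorname{Im}z$. As $v\to e$ we have $b\to0$ on $\mathbb H$, so $B_v^c-h_v^-\to0$ locally uniformly.

For almost every real $E$, the map $h\mapsto\alpha-b^2/(\beta+h)$ is an isometry of $\mathbb H$. It sends $h_v^+$ to $h_o^+$ and $-\overline{B^c_v}$ to $-\bar c$. Therefore
$$d_{\mathbb H}\big(h_v^+,-\overline{B_v^c}\big)<\delta\quad\text{a.e. on }A_{c,\delta}:=\{E\in A:d_{\mathbb H}(h_o^+(E),-\bar c)<\delta\}.\tag{2}$$
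For each $\delta>0$, countably many of the sets $A_{c,\delta}$ cover $A$ up to a null set.

The Herglotz function $-1/(h_v^++B_v^c)$ is bounded by $1/\operatorname{Im}z$, so its imaginary part has integral at most $\pi$ over $\mathbb R$. By (2), $|h_v^++B_v^c|\le C\operatorname{Im}h_v^+$ on $A_{c,1}$. It follows that
$$\int_{A_{c,1}}\frac{dE}{\operatorname{Im}h_v^+(E)}\le C.\tag{3}$$
In particular, $1/\operatorname{Im}h_v^+$ is tight on $A$.

**Lemma 4.1.** *In Case II, consider splittings of $Z$ at vertices $x_k$ of the ray. Take boundedly many cycles of $Z^+$ which are at bounded distance from $x_k$ and whose lengths tend to infinity. Delete some of their edges, at a distance from $x_k$ tending to infinity. Then the change in $h^+_{x_k}$ tends to zero in measure.*

*Proof.* In the limit, the cycles become infinite orbits. Cut each cycle at distance $R$ on both sides of its vertex nearest to $x_k$, and let $D_k$ be the part of $Z^+$ cut off from $x_k$. Choose $R$ so large that the limit of $D_k$, seen from the cuts, is a disjoint union of one-ended graphs. Their ends are cyclic, hence closed.

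Eliminating $D_k$ adds a matrix $M_k(z)$ of bounded size at the cuts. After the deletion it adds a matrix $M_k'(z)$ with the same limit on $\mathbb H$. This limit is real almost everywhere, so $M_k-M_k'\to0$ in measure by Lemma 2.3.

By the resolvent identity and the tightness of Green functions, the two values of $G(x_k,x_k)$ differ by a function tending to zero in measure. Their reciprocals are tight as well, and the lemma follows. ∎

### 4.2. Limits along the ray

**Proposition 4.2.** *Let $Z'$ be a limit of $(Z,v_{k})$ along a sequence of indices tending to infinity, and let $\ell\subset Z'$ be the limit of the ray. The two ends of the line $\ell$ are open on $A$. Every other end of $Z'$ is closed on $A$.*

*Proof.* **Step 1. The ray uses boundedly many edges of each cycle.** In Case I it consists of bridges. In Case II, suppose that it enters cycles at vertices $x_k$ and follows them for distances tending to infinity. As the ray is geodesic, both arcs from the entry to the exit are long. Split $Z$ at $x_k$, and delete the middle edge of each arc. The component of $x_k$ in $Z^+$ becomes finite, so its function $h^+$ is real on $\mathbb R$. By Lemma 4.1, $\operatorname{Im}h^+_{x_k}\to0$ in measure. This contradicts (3).

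**Step 2. The limit is reflectionless.** Let $v\in\ell$ separate the two ends of $\ell$. The graph $Z'$ consists of a backward branch at $v$, a forward branch, and a remaining part $Y$. Assigning $Y$ to one side or the other gives two splittings. We claim that both satisfy
$$h^+=-\overline{h^-}\quad\text{a.e. on }A.\tag{4}$$

Suppose first that neither edge of the ray at the vertices representing $v$ lies on a cycle of length tending to infinity. Then our splitting is a limit of splittings of $Z$, and $h_v^+\to h^+$, $B^c_v\to h^-$ on $\mathbb H$. The map $\kappa$ is Lipschitz for $d_{\mathbb H}$, and $\kappa(-\bar w)=\overline{\kappa(w)}$. By (2) and Lemma 2.3,
$$|\kappa(h^+)-\kappa(-\overline{h^-})|\le C\delta\quad\text{a.e. on }A_{c,\delta}.$$
Since $\delta$ is arbitrary, (4) follows.

Otherwise, delete a distant edge from each of the one or two long cycles involved. This does not change the limit graph, and our splitting is now a limit of splittings of the modified graphs. By Step 1, we can split $Z$ at a vertex $x_k$ of the ray which precedes these cycles and is at bounded distance from them.

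By Lemma 4.1 and (3), the deletion moves $h^+_{x_k}$ by a hyperbolic distance tending to zero in measure on $A$. It does not change $B^c_{x_k}$. In the modified graph, the transfer from $x_k$ to our splitting is again a real Möbius isometry. Hence (2) holds there up to an error tending to zero in measure, and we conclude as before.

**Step 3. The ends of $\ell$ are open.** The graph $Z'$ has finitely many ends, hence finitely many infinite orbits. By Step 1, no deletion is needed if $v$ is far enough along $\ell$ in either direction. For such $v$, Lemma 2.3 and (3) give $\operatorname{Im}h^+>0$ almost everywhere on $A$. By (4), the same holds for $h^-$. Choose $v$ and the splitting so that the forward part is one-ended, and then so that the backward part is one-ended. This shows that both ends are open.

**Step 4. Ends attached at a separating vertex are closed.** Moving $Y$ from one side to the other adds the function $y=-1/G_Y(v,v)-z$ to $h^+$ and subtracts it from $h^-$. The two instances of (4) show that $y$ is real on $A$. By Lemma 2.4, all ends of $Y$ are closed on $A$.

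**Step 5. There are no other ends.** Any other end would be attached to a cycle crossed by $\ell$, at a vertex other than the entry and the exit. By Lemma 2.2, $Z'$ would then consist of a cycle of length $k\ge3$ and weight $w$, with a copy of one rooted graph $(Y',v)$ at each vertex. Put $\mu=-1/G_{Y'}(v,v)$. Diagonalizing the cycle gives
$$G_{Z'}(v,v)=g(\mu),\qquad g(\mu)=\frac1k\sum_{l=0}^{k-1}\frac1{2w\cos(2\pi l/k)-\mu}.$$
Apply (4) at the entry vertex, with $Y'$ as the backward part. We obtain $-1/g(\mu)=\mu-\bar\mu$. Thus $\bar\mu=R(\mu)$ on $A$, where $R(\mu)=\mu+1/g(\mu)$. Since $R$ has real coefficients, $R(R(\mu))=\mu$.

The rational function $R$ has degree $\lfloor k/2\rfloor$. For $k=3$ it equals $2w^2/(\mu-w)$. So $R$ is never an involution, and $\mu$ takes finitely many values on $A$. By boundary uniqueness, $\mu$ is constant. This contradicts $\mu(z)\sim z$ at infinity. ∎

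## 5. Construction of a wire

### 5.1. The trace of the ray

Let $K_n\subset\Gamma_n$ be the subgraph visited infinitely often by the projection of the ray. It is connected, and $f(K_{n+1})=K_n$. In this section, "open" means open on $A$.

**Lemma 5.1.** *Let $Z_0$ be a limit of $(\Gamma_n,u_n)$ with $u_n\in K_n$, and let $K\subset Z_0$ be the limit of $K_n$.*

(i) *Every end of $Z_0$ at which $K$ accumulates is open.*

(ii) *The graph $Z_0$ has one or two open ends. If it has only one, then $u_n$ stays at bounded distance from a Julia port.*

(iii) *Every ray converging to an open end meets $K$ infinitely often.*

*Proof.* Lift $u_n$ to vertices of the ray tending to infinity. We get a finite covering $Z'\to Z_0$ as in Lemma 2.1, and $Z'$ has exactly two open ends by Proposition 4.2. So the degree times the number of open ends of $Z_0$ is two. This proves (ii).

Each open end of $Z_0$ is reached by the projection of a half of $\ell$, and this projection lies in $K$. In a cactus, two rays converging to the same end share infinitely many vertices. This proves (iii).

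For (i), take a one-ended branch toward the given end, over which all the coverings of Lemma 2.1 are trivial. Move the root to a vertex of $K$ in the interior of this branch and repeat the construction. The line $\ell$ passes through the interior of a copy of the branch. That copy is attached at a single vertex, so one half of $\ell$ remains in it. Hence its end is open. ∎

### 5.2. The limit curve

**Lemma 5.2.** *There exist an integer $k\ge1$, an infinite set $\mathbf N$ of integers, and sets of vertices $L_n\subset\Gamma_n$ with the following properties. Put $\mathcal Y=\{y:y[n]\in L_n\text{ for all }n\}$ and $\gamma=\Pi(\mathcal Y)$.*

(i) *For $n\in\mathbf N\cup(\mathbf N+k)$, the sets $K_n$ and $L_n$ are at bounded Hausdorff distance in $\Gamma_n$.*

(ii) *The set $\gamma$ is an arc or a Jordan curve, and $f^k(\gamma)=\gamma$.*

(iii) *If $y,y'\in\mathcal Y$ are close and $n\in\mathbf N$ is large, there is a path in $K_n$ of small Euclidean diameter whose endpoints are at bounded graph distance from $y[n]$ and $y'[n]$.*

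*Proof.* **Case I.** The graph $K_n$ is a cycle surrounding a point $x_n$, with $f(x_{n+1})=x_n$. Its length is unbounded by Lemma 5.1(iii). So infinitely many $x_n$ are critical, and all the $x_n$ equal one fixed critical point.

Take $L_n=K_n$ and $k=1$. Deleting the first letter maps $L_{n+1}$ to $L_n$, so $\gamma$ is the Hausdorff limit of $L_n$. This limit is the boundary of the Fatou component of the fixed critical point, which is a Jordan curve. If $y[m]=y'[m]$, then $y[n]$ and $y'[n]$ are joined along the cycle inside one $(n-m)$-tile. By (F4), this gives (iii).

**Case II.** Here no open end is cyclic. A ray toward an open end therefore eventually runs through finite cycles only. The vertices at which it passes from one cycle to the next represent cut vertices of the graphs $\Gamma_n$ themselves.

Let $x_n,x_n'\in K_n$ be at maximal distance in $\Gamma_n$. This distance tends to infinity by Lemma 5.1. Suppose that a limit rooted at $x_n$ had two open ends. They would give two disjoint branches of $\Gamma_n$, attached at bounded distance from $x_n$, into which $K_n$ penetrates arbitrarily far. One of them misses $x'_n$, and this contradicts maximality. So these limits have one open end, and the same holds at $x'_n$.

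By Lemma 5.1(ii), $x_n$ and $x_n'$ are at bounded distance from the Julia ports of two distinct points $p_n,q_n\in P$. By the pigeonhole principle, there are $k$, $\mathbf N$ and a pair $(p,q)$ such that $(p_n,q_n)=(p,q)$ for all $n\in\mathbf N\cup(\mathbf N+k)$. Let $L_n$ consist of the initial vertices of the port edges of $p$ and $q$, together with all vertices separating them.

Since $K_n$ is connected, $L_n$ lies in a bounded neighborhood of $K_n$. Suppose that $K_n$ had vertices arbitrarily far from $L_n$. Following a simple path in $K_n$ from its last visit to $L_n$, we obtain a limit rooted in $L_n$ which contains a ray in $K$ avoiding the limit of $L_n$. The end of this ray is open.

If $x_n$ is at unbounded distance from the root, a path in $K_n$ toward $x_n$ gives another open end. Every ray toward that end meets the limit of $L_n$ infinitely often, so it differs from the first. The same applies to $x'_n$. We thus obtain either three open ends, or two open ends in a limit rooted at $x_n$ or $x_n'$. Both are impossible. This proves (i).

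The set $L_n$ is linearly ordered from $p$ to $q$. Since tiles are connected, deleting the first letter maps $L_{n+1}$ monotonically into $L_n$. Thus $\mathcal Y$ is a compact ordered set, and $\gamma$ is the Hausdorff limit of $L_n$. By (i), $\gamma$ is connected and $f^k(\gamma)=\gamma$.

If $y\le y'\le y''$, then $y'[n]$ lies on every path from $y[n]$ to $y''[n]$. By (F4), the fibers of $\Pi$ on $\mathcal Y$ are therefore intervals. Every point of $\gamma$ other than $p$ and $q$ separates $\gamma$, so $\gamma$ is an arc.

Finally, suppose $y[m]=y'[m]$. The interval of $L_n$ between $y[n]$ and $y'[n]$ lies in one $(n-m)$-tile. By (i), a simple path in $K_n$ joining vertices near its endpoints stays at bounded graph distance from this interval. This proves (iii). ∎

### 5.3. Proof of Theorem B

By Lemma 2.4, the assumption of §4 holds. We show that $\gamma$ is a component of $f^{-k}(\gamma)$. By (F4),
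$$f^{-k}(\gamma)=\{\Pi(yu):y\in\mathcal Y,\ u\in X^k\}.$$
If $\gamma$ is not a component, then $f^{-k}(\gamma)\setminus\gamma$ accumulates on $\gamma$. Hence there are $u\in X^k$ and $y^i\to y$ in $\mathcal Y$ such that $\Pi(y^iu)\notin\gamma$ and $x=\Pi(yu)\in\gamma$.

Fix a large $i$. For $n\in\mathbf N$, take the path given by Lemma 5.2(iii) for $y^i$ and $y$. Lift it to $\Gamma_{n+k}$, starting at bounded distance from $y^i[n]u$. The lift has small Euclidean diameter. It ends at bounded distance from $y[n]u'$, for some word $u'$ which we may take independent of $n$.

The point $\Pi(yu')$ is a preimage of $\Pi(y)$ close to $x$, so it equals $x$. By (F4) and Lemma 5.2(i), one end of the lifted path is at bounded distance from $K_{n+k}$. The distance from its other end to $K_{n+k}$ tends to infinity, because $\Pi(y^iu)\notin\gamma$.

Make the path simple, and root it at its last vertex in a fixed neighborhood of $K_{n+k}$. In the limit we obtain a ray which eventually avoids the limit of $K_{n+k}$, but which projects into the limit of $K_n$. Its end is open by Lemmas 5.1(i) and 2.1(ii). This contradicts Lemma 5.1(iii). Hence $\gamma$ is a wire. ∎

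## 6. A subset of positive length

We now prove Theorem C. Tiles and the cactus property are not used in this section. Passing to an iterate, assume that $\gamma$ is a component of $f^{-1}(\gamma)$. In the rational case, $\gamma$ is the boundary of the given Fatou component; it is such a component because $J$ contains no critical point.

### 6.1. Neighborhoods of the wire and of its preimages

If $\gamma$ is a Jordan curve, it bounds a fixed Fatou component with center $p$. Let $\hat\gamma$ be the closure of this component. Then $p$ is the only critical point of $f$ in $\hat\gamma$. Put $H_0=a_p+a_p^{-1}$.

If $\gamma$ is an arc with endpoints $p,q$, put $\hat\gamma=\gamma$. Counting the germs of $f^{-1}(\gamma)$ shows that the endpoints are noncritical and map to endpoints. It also shows that the critical points on $\gamma$ are exactly the interior preimages of the endpoints, and that they are simple. By expansion, $f|_\gamma$ has degree at least two. So $p,q\in P$. Put $H_0=\frac12(a_p+a_p^{-1}+a_q+a_q^{-1})$.

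Let $w^0$ be the weights of $H_0$, and let $\varepsilon=\max_p|w_p-w_p^0|$.

Call *elements* the components of the sets $f^{-i}(\hat\gamma)$, $i\ge0$, together with the remaining points of $J$. They are disjoint nonseparating continua. For each element $x$, choose a smooth Jordan domain $V(x)\supset x$ whose closure meets $P$ only inside $x$. For $x\ne\hat\gamma$, we also require this closure to miss $\hat\gamma$. Put $U=V(\hat\gamma)$.

We represent the generators occurring in $H_0$ by loops in $U$. In the case of an arc, these loops run along an arc from $p$ to $q$; this is possible for the spider of the Appendix.

Recall that $f$ expands an orbifold metric away from its superattracting cycles [Mil, §19]. Each component of $f^{-i}(V(x))$ is a disc which contains exactly one component of $f^{-i}(x)$ and lies in an exponentially small neighborhood of it.

If $x\neq\hat\gamma$, the degrees of $f^i$ on these discs are uniformly bounded, since a backward orbit of $x$ meets each critical point at most once. It follows that only finitely many elements have diameter larger than any given positive number. So each $x$ has a neighborhood $V'(x)$ such that every element meeting $\overline{V'(x)}$ lies in $V(x)$. Cover $J\setminus U$ by finitely many such sets $V_l'$, belonging to elements other than $\hat\gamma$, and let $V_l$ be the corresponding domains.

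Call *pieces* the components of $f^{-1}(U)$ and of the sets $f^{-1}(V_l)$. A *chain* is a sequence of at most four pieces in which consecutive closures intersect.

**Lemma 6.1.** *After replacing $f$ by an iterate, every chain meeting $\overline{V_l'}$ is relatively compact in $V_l$, and every chain meeting $\hat\gamma$ is relatively compact in $U$.*

*Proof.* As $i\to\infty$, every Hausdorff limit of pieces for $f^i$ is contained in an element. Elements are disjoint, so the same is true for every limit of chains. The choice of $V_l'$ gives the result. ∎

Let $d$ be the degree of this iterate. Let $U_1\Subset U$ be the piece containing $\hat\gamma$.

### 6.2. Decay away from the wire

For $n\ge j$, a *$j$-box* of $\Gamma_n$ is the set of vertices in a component of $f^{j-n}(V_l)$. Its *core* consists of the vertices sent into $V'_l$ by $f^{n-j}$. A *$j$-cell* is the set of vertices in a component of $f^{j-n}(U)$.

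Take $j_0$ large, and let $j\ge j_0$. The graph $\Gamma_j$ is close to $J$ and its edges are short. Thus every vertex lies in a $j$-cell or in the core of a $j$-box. Both endpoints of an edge leaving a $j$-cell lie in cores.

The domains $V_l$ have finitely many covers of bounded degree branched over $P$. Hence the restrictions of $H$ to the $j$-cells lying over pieces relatively compact in some $V_l$ form at most $C$ matrices, each of size at most $Cd^j$. Here and below, $C$ is independent of $j$, $j_0$ and $\varepsilon$. Let $S_j$ be the set of eigenvalues of these matrices.

A connected component of the graph of $H_0$ lies in a $0$-cell. If it meets the core of a $j_0$-box, then it lies in that box together with its neighbors, by the proof of Lemma 6.1. The eigenvalues of $H_0$ on such components form a finite set $S$, independent of $\varepsilon$. Choose $\eta>0$ with $4\eta|S|<1/j_0$, and put
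$$\mathcal G=\{E:\operatorname{dist}(E,S)\ge2\eta,\ \operatorname{dist}(E,S_j)\ge2d^{-2j}\text{ for all }j\ge j_0\}.$$
Then
$$|\mathbb R\setminus\mathcal G|\le 1/j_0+Cd^{-j_0}.\tag{5}$$

**Lemma 6.2.** *There is a constant $C_0$, depending on $j_0$, with the following property. Put $\tau_j=(C_0\varepsilon)^{2^{j-j_0}}$. Suppose that $\operatorname{dist}(E,S)\ge\eta$ and that $\operatorname{dist}(E,S_i)\ge d^{-2i}$ for $j_0\le i<j$. If $(H-E)\psi=0$ on a $j$-box, and $|\psi|\le1$ on the box and its neighbors, then $|\psi|\le\tau_j$ on its core.*

*Proof.* Let $\sigma_j$ be the best bound on the core. On a component of the graph of $H_0$ we have $(H_0-E)\psi=(H_0-H)\psi$. This gives $\sigma_{j_0}\le C(j_0)\varepsilon$.

Now start from a vertex in the core of a $(j+1)$-box. If it lies in the core of a $j$-box, we bound $\psi$ there by $\sigma_j$ times its maximum on that box and its neighbors. Otherwise it lies in a $j$-cell. Inverting $H-E$ on the cell bounds $\psi$ by $Cd^{3j}$ times its maximum on the outer neighbors of the cell. These neighbors lie in cores, and we then gain the factor $\sigma_j$.

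Perform this procedure twice. The sets involved project to a chain, so by Lemma 6.1 they remain in the $(j+1)$-box together with their neighbors. We obtain $\sigma_{j+1}\le(Cd^{3j}\sigma_j)^2$. Thus the numbers $s_j=C^2d^{6j+6}\sigma_j$ satisfy $s_{j+1}\le s_j^2$, and the lemma follows. ∎

### 6.3. Periodic approximation

In the case of a Jordan curve, puncture $U$ and $U_1$ at $p$. In the case of an arc, give them cone points of order two at $p$ and $q$. Their fundamental group is then infinite cyclic or infinite dihedral. The map $f:U_1\to U$ is a covering of orbifolds, and the inclusion $U_1\subset U$ induces an isomorphism of fundamental groups.

We can therefore form nested universal covers $\varphi_j:\mathbb U_j\to U$, with
$$\mathbb U_j=\varphi_{j+1}^{-1}(U_1),\qquad\varphi_j=f\circ\varphi_{j+1}\ \text{ on }\mathbb U_j.$$
Let $\Omega_j\subset\mathbb U_j$ be the preimage of the vertices of $\Gamma_j$. Lifting edges turns $\bigcup_j\Omega_j$ into a graph covering every $\Gamma_n$. It has the following properties.

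- On $\Omega_0$, the operator $H_0$ is the adjacency operator of $\mathbb Z$.
- For $j\ge j_0$, all edges at the vertices of $\Omega_j$ lie in $\mathbb U_{j+1}$. The translations in the deck group of $\varphi_{j+1}$ make $\Omega_j$, with these edges, a periodic graph having $O(d^j)$ vertices per period.
- Any finite subset of $\Omega_j$, with its neighbors, has a translate which embeds in $\Gamma_n$ for large $n$.

Put $t_j=C_1d^j\tau_j$, with a large constant $C_1$. Let $F_j$ be the set of $E$ for which some finitely supported $\psi$ on $\Omega_j$ satisfies $\|(H-E)\psi\|<t_j\|\psi\|$. By the first and third properties,
$$[-2,2]\subset F_{j_0},\qquad\operatorname{dist}(E,\Sigma)<t_j\ \text{ for }E\in F_j.\tag{6}$$

**Lemma 6.3.** *The set $F_j$ has at most $Cd^{2j}$ components. For small $\varepsilon$, every point of $F_j\cap\mathcal G$ is within distance $2t_j$ of $F_{j+1}$.*

*Proof.* By Floquet decomposition, $E\in F_j$ if and only if a rectangular matrix $M(\theta,E)$ of size $O(d^j)$ has a singular value less than $t_j$ for some $\theta$. The set of these pairs $(\theta,E)$ is open, and its boundary lies in the curve $\det(M^*M-t_j^2)=0$. In the coordinates $(\tan(\theta/2),E)$, this is a real algebraic curve of degree $O(d^j)$. Its complement has $O(d^{2j})$ components, which proves the first claim.

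Let $E\in F_j\cap\mathcal G$. Use the period of $\Omega_{j+2}$, and let $N=O(d^j)$ be the number of vertices per period. Norms are now taken over one period. There is a unit Bloch function $\psi$, supported in $\Omega_j$, with $\|(H-E)\psi\|<t_j$.

Expand $\psi$ in the Bloch eigenfunctions of the restriction of $H$ to $\Omega_{j+2}$, with the same quasimomentum. At least three quarters of its squared norm lies within $2t_j$ of $E$. So there is a unit eigenfunction $\phi$, with eigenvalue $E'$, such that
$$|E'-E|\le2t_j,\qquad|\langle\phi,\psi\rangle|\ge\frac1{2\sqrt N}.$$
For small $\varepsilon$, we have $2t_j\le\min(\eta,d^{-2j})$ for all $j\geq j_0$. Thus Lemma 6.2 applies to $E'$ at scale $j+1$.

Both endpoints of an edge leaving $\Omega_{j+1}$ lie in cores of $(j+1)$-boxes. Such a box is a copy, under $\varphi_{j+2}$, of the vertices in a piece whose closure meets $\overline{U_1}$. By Lemma 6.1 it lies in $\Omega_{j+2}$. Since $|\phi|\le1$, we get $|\phi|\le\tau_{j+1}$ at these endpoints.

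Let $\phi'$ be $\phi$ on $\Omega_{j+1}$ and zero elsewhere. Then
$$\|(H-E')\phi'\|\le C\sqrt N\,\tau_{j+1},\qquad\|\phi'\|\ge\frac1{2\sqrt N}.$$
For $C_1$ large enough, this gives $E'\in F_{j+1}$. ∎

*Proof of Theorem C.* By Lemma 6.3, $|(F_j\cap\mathcal G)\setminus F_{j+1}|\le Cd^{2j}t_j$. By (6), $\bigcap_{j\ge j_0}F_j\subset\Sigma$ for small $\varepsilon$. Using (5), we obtain
$$\big|[-2,2]\setminus\Sigma\big|\le\frac1{j_0}+Cd^{-j_0}+C\sum_{j\ge j_0}d^{3j}(C_0\varepsilon)^{2^{j-j_0}}.$$
Let $\varepsilon\to0$, and then let $j_0\to\infty$. ∎

## 7. Application to the spectrum

*Proof of the Main Theorem.* Theorem C gives (1)⇒(2), Theorem A gives (2)⇒(3), and Theorem B gives (3)⇒(1).

An orbital graph is infinite and connected. Every monic polynomial of degree $n$ in $H$ has an entry at least $(\min_pw_p)^n$ between vertices at distance $n$. Thus $\Sigma$ has positive logarithmic capacity and is uncountable. If $f$ has no wire, then $|\Sigma|=0$, and the Cantor–Bendixson theorem gives the last assertion. ∎

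**Corollary 7.1.** *For all standard generators and weights, $\Sigma$ has measure zero for $z^2+i$. The same holds for $z^d+c$ whenever $d\ge3$ and $0$ is strictly preperiodic.*

*Proof.* These polynomials have no bounded Fatou component, so a wire would be an arc. By §6.1, its endpoints would be postcritical and it would contain a simple critical point of an iterate. The latter is impossible for $d\ge3$.

For $z^2+i$, the Hubbard tree is a tripod with endpoints $i$, $i-1$ and $-i$. Its center is fixed, and the three germs there are permuted cyclically. So no arc joining two endpoints is a component of its preimage under an iterate: the image of such an arc eventually contains all three germs. ∎

## Appendix: Invariant spiders

We recall the construction by supporting rays, due to Poirier [Poi] (see also [Nek, Chapter 6]), and check the property used in §6.1.

Pass to an iterate for which $f(P)$ consists of fixed points and the external rays landing at these points are fixed. At a fixed point of $P\cap J$, take one of these rays as the leg.

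At a fixed critical point, take a fixed internal ray of its Fatou component $\Delta$, landing at a point $z$. The external rays landing at $z$ cut the plane into sectors, one of which contains $\Delta$. Continue the leg along the boundary ray of this sector which comes first counterclockwise. This ray is fixed.

At every other point $p\in P$, take a leg of the same kind which maps to the leg of $f(p)$. Finally, push each leg issued from a Fatou component slightly into its own sector, near $z$ and along the external ray. The legs are now disjoint. A pushed leg lifts to a leg pushed to the same side, so the spider is invariant up to isotopy.

**Lemma A.1.** *Let $\gamma$ be a wire which is an arc with endpoints $p,q$. For small enough pushes, every neighborhood of $\gamma$ contains an arc from $p$ to $q$ which meets the spider only at its endpoints.*

*Proof.* The arc $\gamma$ contains no subarc of the boundary of a bounded Fatou component. Indeed, the forward images of such a subarc cover a Jordan curve, while $\gamma$ is periodic.

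Consider a leg issued from $\Delta$ and passing through $z$. If $z\notin\gamma$, the leg misses $\gamma$, and so does a small push of it.

Suppose that $z\in\gamma$. The part of the filled Julia set in the open sector of $\Delta$ is path connected. If $\gamma$ entered this sector, a subarc of $\gamma$ starting at $z$ could be closed up through $\Delta$ into a Jordan curve in the filled Julia set. The interior of this curve would lie in $\Delta$. Then $\gamma$ would contain a subarc of $\partial\Delta$, which is impossible. So the pushed leg misses $\gamma$.

The remaining legs are external rays, which can meet $\gamma$ only at their landing points. At each such point in the interior of $\gamma$, make a small detour on the side opposite to the leg. ∎
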